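# Smooth surfaces in $\mathbb P^4$ of arbitrary irregularity, and a surface of degree 20 not of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge1$ we construct a smooth surface in $\mathbb P^4_{\mathbb C}$ of irregularity $g$ and degree $2g^2+2g+1$. The irregularity of smooth surfaces in $\mathbb P^4$ is therefore unbounded; the largest value previously known was $2$. We also embed an abelian surface blown up at $25$ points in $\mathbb P^4$ with degree $20$. This disproves the conjecture that smooth surfaces in $\mathbb P^4$ not of general type have degree at most $15$.

## 1. Introduction

We work over $\mathbb C$. We address two long-standing problems about smooth surfaces in $\mathbb P^4$.

**Is the irregularity bounded?** By the Barth–Larsen theorem, a smooth subvariety of codimension two in $\mathbb P^n$ is simply connected when $n\ge5$. In $\mathbb P^4$ there are surfaces with $q=h^1(\mathcal O)>0$, but very few have been found. Aure, Decker, Hulek, Popescu and Ranestad [ADHPR2] give a unified construction of the six families known in 1996:

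- the elliptic quintic scrolls;
- the abelian surfaces of degree $10$ [HM], and two families of blown-up abelian surfaces of degree $15$;
- the bielliptic surfaces of degree $10$ [Se], and the blown-up bielliptic surfaces of degree $15$ [ADHPR1].

Elliptic conic bundles of degree $8$ [ADS] and irregular elliptic surfaces of degree $12$ [AR] were found later. All these surfaces, and their pullbacks under finite self-maps of $\mathbb P^4$, have $q\le2$. Naie and Reider [NR1, NR2] proved upper bounds under additional hypotheses. For example, $q\le3$ for minimal surfaces of Albanese dimension two on a quintic hypersurface. To my knowledge, no example with $q\ge3$ was known, and boundedness was open.

**Theorem A.** *Let $g\ge1$ and $N=2g^2+2g+1$. There is a smooth connected surface $S\subset\mathbb P^4$ of degree $N$ which is a cyclic étale cover of degree $N$ of the symmetric square of a curve of genus $g$. It satisfies*
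$$q(S)=g,\qquad \pi_1(S)\cong\mathbb Z^{2g}.$$

For $g=1$ this is the elliptic quintic scroll. For $g=2$ it is an abelian surface blown up at $13$ points, of degree $13$, which is already new. For $g\ge3$ it is of general type.

**What is the largest degree of a surface not of general type?** Ellingsrud and Peskine [EP] proved that this degree is bounded. Braun and Fløystad [BF] obtained the bound $105$, and Decker and Schreyer [DS] the bound $52$; the preprint [Co] states $46$. The largest known examples had degree $15$, and $15$ was conjectured to be the sharp bound (see the introductions of [ADHPR2] and [Po]).

**Theorem B.** *Let $(A,M)$ be a $(1,15)$-polarized abelian surface with $\operatorname{End}(A)=\mathbb Z$, for instance a very general one. The blow-up of $A$ at a suitable subgroup of order $25$ embeds in $\mathbb P^4$ as a smooth surface of degree $20$ and sectional genus $36$. The exceptional curves are conics.*

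The two proofs are independent, and neither uses computer calculation.

For Theorem A we embed a symmetric square in a cyclic quotient of $\mathbb P^4$ and take its preimage. The curves carry a torsion divisor class of order $2g^2+2g+1$. Families of hyperelliptic curves with this property were constructed by Leprévost [Le] for arithmetic purposes, and we use his method to write them down.

For Theorem B we use the Heisenberg group and its involution, as in [HM] and [ADHPR2]. A parity count produces a linear system that is not expected to exist.

## 2. Proof of Theorem A

### 2.1. The curve

Fix $g\ge1$. For $t\in\mathbb C^*$ put
$$a=tx^g+(x-1)^g,\qquad b=tx^g-(x-1)^g .$$
Since $a^2-b^2=4tx^g(x-1)^g$, we can define
$$f=a^2-4t\,x^{g+1}(x-1)^g=b^2-4t\,x^g(x-1)^{g+1}.\tag{1}$$
This polynomial has degree $2g+1$, with $f(0)=1$ and $f(1)=t^2$.

**Lemma 1.** *For all but finitely many $t$, the roots of $f$ are simple.*

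*Proof.* Put $r=tx^g/(x-1)^g$. Then
$$\frac{f}{tx^g(x-1)^g}=r+r^{-1}+2-4x,\qquad \frac{r'}{r}=-\frac{g}{x(x-1)}.$$
At a root of $f$ we have $r+r^{-1}=4x-2$, hence $(r-r^{-1})^2=16x(x-1)$. At a multiple root we also have $(r-r^{-1})r'/r=4$. Squaring gives $x(x-1)=g^2$. This leaves finitely many values of $x$, hence of $r$, hence of $t$. ∎

Fix $t$ such that $f$ has simple roots. Let $C$ be the smooth projective curve $y^2=f(x)$, of genus $g$, and let $\iota$ be the involution $y\mapsto-y$. We call the fixed points of $\iota$ Weierstrass points. Let $P_0$ be the point at infinity, and put
$$P_1=(0,a(0)),\quad P_2=\iota P_1,\quad P_3=(1,a(1)),\quad P_4=\iota P_3 .$$
These five points are distinct. Since $b(0)=-a(0)$ and $b(1)=a(1)$, equation (1) gives
$$
\begin{aligned}
\operatorname{div}(x)&=P_1+P_2-2P_0,\\
\operatorname{div}(x-1)&=P_3+P_4-2P_0,\\
\operatorname{div}(a-y)&=(g+1)P_1+gP_3-(2g+1)P_0,\\
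\operatorname{div}(b-y)&=gP_2+(g+1)P_3-(2g+1)P_0 .
\end{aligned}\tag{2}
$$
Write $C^\circ=C\setminus\{P_0\}$.

**Lemma 2.** *The map $\nu=(a:b:y):C^\circ\to\mathbb P^2$ is an injective morphism. It is an immersion away from $P_1,\dots,P_4$.*

*Proof.* The polynomials $a,b$ have no common zero, so $\nu$ is a morphism. The points where $a^2=b^2$ are $P_1,\dots,P_4$. They have the four distinct images $(1:-1:\pm1)$ and $(1:1:\pm1)$. On their complement,
$$x=\frac{a^2-y^2}{a^2-b^2},\qquad y=2tx^g\cdot\frac{y}{a+b}.$$
These formulas give a regular left inverse of $\nu$. ∎

### 2.2. A map to a cyclic quotient of $\mathbb P^4$

Let $G=\mu_N$ act on $\mathbb P^4$ by
$$\zeta\cdot(z_0:\dots:z_4)=(z_0:\zeta^{g}z_1:\zeta^{-g}z_2:\zeta^{-g-1}z_3:\zeta^{g+1}z_4).$$
Up to sign, the differences of the five weights are $1,\ g,\ g+1,\ 2g,\ 2g+1,\ 2g+2$. All are prime to $N$, because $N=2g(g+1)+1$ and $2N=(2g+1)^2+1$. So $G$ acts freely outside the five coordinate points.

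The invariant Laurent monomials $z^m$ of degree zero are indexed by the lattice
$$\Lambda=\Big\{m\in\mathbb Z^5:\ \sum m_i=0,\quad g(m_1-m_2)-(g+1)(m_3-m_4)\equiv0 \pmod N\Big\}.$$
It has index $N$ in the lattice $\{\sum m_i=0\}$. The coefficient vectors of the four divisors (2) belong to $\Lambda$. They form a basis, because after dropping $m_0$ their determinant is
$$\det\begin{pmatrix}1&1&0&0\\0&0&1&1\\g+1&0&g&0\\0&g&g+1&0\end{pmatrix}=\pm\big(g^2+(g+1)^2\big)=\pm N.$$
Sending this basis to $x,\ x-1,\ a-y,\ b-y$ defines a homomorphism
$$\Lambda\to\mathbb C(C)^*,\quad m\mapsto h_m,\qquad\text{with}\quad \operatorname{div}h_m=\sum m_iP_i .$$

Let $\Sigma=C^{(2)}$ be the symmetric square, and let $D_i=\{P_i+Q:Q\in C\}$. The $D_i$ are smooth, numerically equivalent copies of $C$. For $i\ne j$, the curves $D_i$ and $D_j$ meet transversally at the single point $P_i+P_j$. No three of them meet.

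For $h\in\mathbb C(C)^*$, define a rational function on $\Sigma$ by $\operatorname{Nm}h\,(P+Q)=h(P)h(Q)$. Then $\operatorname{div}\operatorname{Nm}h_m=\sum m_iD_i$.

On a small analytic ball $U\subset\Sigma$, choose equations $s_i$ for the divisors $D_i\cap U$. The map $m\mapsto \operatorname{Nm}h_m/s^m$ is a homomorphism $\Lambda\to\mathcal O(U)^*$. Its target is a divisible group, so it extends to $\mathbb Z^5$. After multiplying the $s_i$ by units, we may therefore assume that
$$s^m=\operatorname{Nm}h_m\qquad\text{for all }m\in\Lambda.\tag{3}$$

At most two of the $s_i$ vanish at any point. Hence $(s_0:\dots:s_4)$ maps $U$ into the locus of $\mathbb P^4$ where $G$ acts freely.

Two choices satisfying (3) differ by units $e_i$ with $e^m=1$ for all $m\in\Lambda$. At each point, $(e_0:\dots:e_4)$ is then an element of the diagonal torus annihilated by $\Lambda$, that is, an element of $G$. So the local maps glue to a holomorphic, and hence algebraic, map
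$$\varphi:\Sigma\longrightarrow\mathbb P^4/G .$$
It satisfies $\varphi^*z^m=\operatorname{Nm}h_m$. The quotient map $\mathbb P^4\to\mathbb P^4/G$ is étale over its image.

The local description also gives the following facts.

$(*)$ *The point $\varphi(\sigma)$ determines which $D_i$ contain $\sigma$. The kernel of $d\varphi_\sigma$ is tangent to every $D_i$ through $\sigma$. In particular, $\varphi$ is an immersion at $P_i+P_j$ for $i\neq j$.*

### 2.3. The map is an embedding

**Proposition 3.** *The map $\varphi$ is a closed embedding.*

*Proof.* By $(*)$, it suffices to show that the restrictions of $\varphi$ to $\Sigma^\circ=\Sigma\setminus D_0$ and to $D_0$ are both injective immersions.

**Step 1: five functions on $\Sigma^\circ$.** For $\sigma=P+Q\in\Sigma^\circ$, denote values at $P$ and $Q$ by subscripts $1$ and $2$.

By (1) and (2), each of $x,\ x-1,\ a\pm y,\ b\pm y$ is a constant multiple of some $h_m$ with $m_1,\dots,m_4\ge0$. Their norms are therefore pullbacks of regular functions on $\{z_0\ne0\}/G$. So are the following five functions:
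$$
\begin{aligned}
x_1x_2&=\operatorname{Nm}x,\\
x_1+x_2&=1+\operatorname{Nm}x-\operatorname{Nm}(x-1),\\
y_1y_2&=\tfrac12\big(\operatorname{Nm}(a+y)+\operatorname{Nm}(a-y)\big)-a_1a_2,\\
\alpha:=a_1y_2+a_2y_1&=\tfrac12\big(\operatorname{Nm}(a+y)-\operatorname{Nm}(a-y)\big),\\
\beta:=b_1y_2+b_2y_1&=\tfrac12\big(\operatorname{Nm}(b+y)-\operatorname{Nm}(b-y)\big).
\end{aligned}
$$
Here we use that $a_1a_2$ is a polynomial in $x_1+x_2$ and $x_1x_2$.

Let $\iota$ act on $\Sigma^\circ$ by $P+Q\mapsto\iota P+\iota Q$. The ring $\mathcal O(C^\circ\times C^\circ)$ is free over $\mathbb C[x_1,x_2]$ with basis $1,y_1,y_2,y_1y_2$. It follows that the first three functions generate $\mathcal O(\Sigma^\circ)^\iota$. Thus $\varphi$ separates distinct $\iota$-orbits in $\Sigma^\circ$, and it is an immersion at every point not fixed by $\iota$.

**Step 2: injectivity on $\Sigma^\circ$.** Suppose that $\varphi(\sigma)=\varphi(\iota\sigma)$. The functions $\alpha$ and $\beta$ are odd under $\iota$, so both vanish at $\sigma$. This says that
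$$y_2\,(a_1,b_1,y_1)=-y_1\,(a_2,b_2,-y_2).$$
Since $(a_i,b_i)\ne(0,0)$, either $y_1=y_2=0$, or both are nonzero and $\nu(P)=\nu(\iota Q)$. In the second case $P=\iota Q$ by Lemma 2. In both cases $\sigma=\iota\sigma$.

**Step 3: immersion at the fixed points of $\iota$ in $\Sigma^\circ$.** There are three kinds of fixed point.

*(i) $\sigma=P+Q$ with $P\ne Q$ Weierstrass points.* Here $y_1,y_2$ are local coordinates, and at $\sigma$
$$d\alpha=a_2\,dy_1+a_1\,dy_2,\qquad d\beta=b_2\,dy_1+b_1\,dy_2.$$
These are independent, because $(a_1:b_1:0)\ne(a_2:b_2:0)$ by Lemma 2.

*(ii) $\sigma=2P$ with $P$ a Weierstrass point.* Here $y_1+y_2$ and $y_1y_2$ are local coordinates. Near $P$ the function $a$ is an even power series in $y$. Hence $\alpha-a(P)(y_1+y_2)$ is divisible by $y_1y_2(y_1+y_2)$, and similarly for $\beta$. So at $\sigma$
$$d\alpha=a(P)\,d(y_1+y_2),\qquad d\beta=b(P)\,d(y_1+y_2).$$
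At least one of these is nonzero. Together with $d(y_1y_2)$ it spans the cotangent space.

*(iii) $\sigma=P+\iota P$ with $y(P)\ne0$.* If $P$ is one of $P_1,\dots,P_4$, apply $(*)$. Otherwise use the local coordinates $x_1,x_2$, and write $a/y=u(x)$ and $b/y=v(x)$ near $P$. Then
$$\alpha=y_1y_2\big(u(x_1)-u(x_2)\big),\qquad\beta=y_1y_2\big(v(x_1)-v(x_2)\big).$$
By Lemma 2, $u'$ and $v'$ do not both vanish at $x(P)$. So one of $d\alpha,d\beta$ is a nonzero multiple of $dx_1-dx_2$ at $\sigma$. Together with $d(x_1+x_2)$ it spans the cotangent space.

**Step 4: the curve $D_0$.** Identify $D_0$ with $C$ by $Q\mapsto P_0+Q$. By $(*)$ we need only consider $C'=C\setminus\{P_1,\dots,P_4\}$.

If $m\in\Lambda$ has $m_0=0$, then $z^m$ is regular along $\varphi(C')$. It pulls back to $h_m(P_0)\,h_m$, and $h_m(P_0)\ne0$. This applies to the two functions
$$\frac{x}{x-1}\qquad\text{and}\qquad w=\frac{a-y}{b-y}.$$

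The first separates $\iota$-orbits and is a local coordinate away from the Weierstrass points. If $Q\in C'\setminus\{P_0\}$ and $w(Q)=w(\iota Q)$, then $y(a-b)=0$ at $Q$. Since $a-b=2(x-1)^g\ne0$ there, $Q=\iota Q$. This proves injectivity.

At a finite Weierstrass point, $dw=(a-b)b^{-2}\,dy\neq0$. At $P_0$, the function $w-1=2(x-1)^g/(b-y)$ has a simple zero by (2). So $\varphi|_{D_0}$ is an immersion. ∎

### 2.4. Conclusion

Let $S\subset\mathbb P^4$ be the preimage of $\varphi(\Sigma)$. By Proposition 3, $S\to\Sigma$ is an étale $G$-cover, so $S$ is smooth of pure dimension two. Any two surfaces in $\mathbb P^4$ meet, so $S$ is connected.

The hyperplane $z_0=0$ cuts out the preimage of $D_0$. Hence $\deg S=N\,D_0^2=N$.

Finally, $\pi_1(\Sigma)\cong H_1(C,\mathbb Z)\cong\mathbb Z^{2g}$ [Ma]. Its finite-index subgroup $\pi_1(S)$ is also isomorphic to $\mathbb Z^{2g}$, and so $q(S)=g$. This proves Theorem A. ∎

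**A numerical check.** Let $H$ be the hyperplane class of $S$. The standard invariants of $C^{(2)}$ give
$$HK_S=N(2g-3),\qquad K_S^2=N(g-1)(4g-9),\qquad\chi(\mathcal O_S)=\tfrac12N(g-1)(g-2).$$
With $d=N$, the double point expression is
$$d^2-10d-5HK_S-2K_S^2+12\chi(\mathcal O_S)=N\,(N-2g^2-2g-1).$$
It vanishes, as it must for a smooth surface in $\mathbb P^4$. This identity was not used in the proof.

**Corollary 4.** *Every smooth projective fourfold contains smooth connected surfaces of arbitrarily large irregularity.*

*Proof.* Choose a finite surjection from the fourfold to $\mathbb P^4$. By Kleiman's transversality theorem, the preimage of a general projective translate of $S$ is smooth of pure dimension two. Each of its components surjects onto that translate, and so has irregularity at least $g$. ∎

## 3. Proof of Theorem B

### 3.1. Two standard tools

The first tool is Halphen's bound [Ha, Chapter 3]. *An integral curve of degree $d$ in $\mathbb P^3$ that lies on no quadric has arithmetic genus at most $d^2/6-d/2+1$.* For $d=20$, the arithmetic genus is therefore at most $57$.

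The second is a form of the double point formula.

**Lemma 5.** *Let $S$ be a smooth projective surface. Let $\psi:S\to\mathbb P^4$ be a finite morphism that is a closed embedding over the complement of a finite subset of $\mathbb P^4$. Put $H=\psi^*\mathcal O(1)$ and $d=H^2$. If*
$$d^2-10d-5HK_S-2K_S^2+12\chi(\mathcal O_S)=0,\tag{4}$$
*then $\psi$ is a closed embedding.*

*Proof.* Let $B$ be the blow-up of $S\times S$ along the diagonal, with exceptional divisor $F$ and projections $p_1,p_2$ to $S$. Put $\mathcal Q=\psi^*T_{\mathbb P^4}(-1)$. The composite $p_2^*\mathcal O(-H)\to\mathcal O^5\to p_1^*\mathcal Q$ vanishes on $F$. It therefore gives a section of the rank four bundle
$$\mathcal W=p_1^*\mathcal Q\otimes p_2^*\mathcal O(H)\otimes\mathcal O(-F).$$
The zeros of this section are the pairs of distinct points with the same image, and the tangent directions killed by $d\psi$. By the double point formula [Fu, §9.3], $\deg c_4(\mathcal W)$ is the left side of (4).

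By hypothesis, the zero set consists of finitely many points and finitely many fibres of $F\to S$. On such a fibre, $\mathcal W\cong\mathcal O_{\mathbb P^1}(1)^4$. So $\mathcal W$ is ample and globally generated on each component of the zero set.

The class $c_4(\mathcal W)$ is obtained by intersecting the normal cone of the zero scheme with the zero section. By Fulton–Lazarsfeld positivity [Fu, Theorem 12.1], an irreducible four-dimensional cone in an ample, globally generated bundle of rank four has positive intersection with the zero section. Thus (4) forces the zero set to be empty. ∎

### 3.2. The linear system

Since $\operatorname{End}(A)=\mathbb Z$, the surface $A$ is simple and $\operatorname{NS}(A)=\mathbb ZM$, with $M^2=30$. Take $M$ symmetric and put $L=M^{\otimes2}$. Then $L^2=120$ and $h^0(L)=60$. We use the basic theory of theta groups [Mu, §1].

The kernel of the polarization $M$ is isomorphic to $(\mathbb Z/15)^2$. Let $T\cong(\mathbb Z/5)^2$ be its $5$-torsion subgroup. The commutator pairing of $M$ is nondegenerate on $T$, and that of a bundle of class $kM$ is its $k$-th power. The line bundle of a $T$-invariant divisor is $T$-linearized, so its pairing is trivial on $T$. Hence:
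$$\text{every $T$-invariant divisor on $A$ has class in }5\mathbb ZM.\tag{5}$$

The elements of order dividing $5$ in the theta group of $L$ that lie over $T$ form a Heisenberg group $\mathcal H$ of order $125$. For each nontrivial character of its centre, $\mathcal H$ has a unique irreducible representation, of dimension $5$. Thus
$$H^0(L)=V\otimes U,\qquad U=\operatorname{Hom}_{\mathcal H}(V,H^0(L)),$$
where $V$ is irreducible, $\dim V=5$ and $\dim U=12$.

From now on, $\iota$ denotes the involution $-1$ of $A$. Since $L$ is the square of a symmetric bundle, $\iota$ lifts to $L$ so as to act trivially on the fibres over all $16$ fixed points. By the holomorphic Lefschetz formula, its trace on $H^0(L)$ is $16/4=4$.

This lift normalizes $\mathcal H$, fixes its centre and induces $-1$ on $T$. By the uniqueness of $V$ and Schur's lemma, there is a compatible involution of $V$, unique up to sign. The space $\operatorname{End}(V)$ is a sum of $25$ lines indexed by $T$. Conjugation by the involution permutes them and fixes only the line of scalars. So the trace on $\operatorname{End}(V)$ is $1$, and the trace on $V$ is $\pm1$.

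Choose the sign so that the trace on $V$ is $1$. The induced involution of $U$ then has trace $4$. The eigenspaces have dimensions
$$\dim V_+=3,\qquad\dim V_-=2,\qquad\dim U_+=8.$$

For $u\in U_+$, the sections in $V_+\otimes u$ are even and those in $V_-\otimes u$ are odd. Vanishing to order at least two at the origin imposes one linear condition on an even section and two on an odd section. Requiring this of all sections in $V\otimes u$ therefore imposes at most
$$3\cdot1+2\cdot2=7$$
linear conditions on $u$. Since $\dim U_+=8$, there is a nonzero solution. Fix one.

The linear system $|V\otimes u|$ has projective dimension four and is $T$-invariant. So its members have multiplicity at least two at every point of $T$.

Let $S$ be the blow-up of $A$ at $T$, and let $E$ be the sum of the $25$ exceptional curves. Put $H=L-2E$. Then $K_S=E$, and
$$H^2=20,\qquad HK_S=50,\qquad K_S^2=-25,\qquad\chi(\mathcal O_S)=0.\tag{6}$$
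These numbers satisfy (4), since $400-200-250+50=0$. It remains to show that our system, viewed inside $|H|$, defines a morphism satisfying the other hypotheses of Lemma 5.

### 3.3. The system embeds $S$

**Step 1: there are no base points on $S$.** The fixed part of the system on $A$ is $T$-invariant, of class $kM$ with $0\le k\le2$. By (5) it is zero.

Let $\mu\ge2$ be the multiplicity of a general member at the points of $T$. Intersecting two general members gives $25\mu^2\le120$, so $\mu=2$. Hence the system in $|H|$ has no fixed curve, and it has at most $H^2=20$ base points.

The group $T$ acts freely on $S$, so the number of base points is divisible by $25$. It is therefore zero. We obtain a $T$-equivariant morphism $\psi:S\to\mathbb P^4$ whose image $Y$ is a nondegenerate surface.

**Step 2: invariant curves have large degree.** We claim that
$$H\Gamma\ \text{ is a positive multiple of $50$ for every $T$-invariant effective divisor }\Gamma\neq0\text{ on }S.\tag{7}$$
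By (5), $\Gamma\equiv5jM-mE$ for some integers $j\ge 0$ and $m$. So $H\Gamma=50(6j-m)$, and this is nonnegative by Step 1.

Suppose that $H\Gamma=0$. We may assume that $\Gamma$ is the reduced $T$-orbit of an irreducible curve. Then $\Gamma\ne E$, so $j\ge1$ and $m=6j$. The irreducible curve $\Gamma/T$ satisfies
$$2p_a(\Gamma/T)-2=\frac{\Gamma^2+K_S\Gamma}{25}=6j-6j^2\le0 .$$
It is birational to a curve on the simple abelian surface $A/T$. Every such curve has geometric genus at least two, a contradiction. This proves (7).

Applying (7) to the orbit of any curve shows that $\psi$ contracts no curve. Thus $\psi$ is finite.

**Step 3: $\psi$ is birational onto $Y$.** Let $e$ be its degree. Since $\deg Y=20/e\ge3$, we have $e\in\{1,2,4,5\}$.

Let $R$ be the ramification divisor of $S$ over the normalization of $Y$. Let $\gamma$ be the geometric genus of a general hyperplane section of $Y$. By Bertini and (6), the preimage of that section in $S$ is a smooth connected curve of genus $36$. Hurwitz's formula gives
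$$70=e(2\gamma-2)+HR.$$
The divisor $R$ is $T$-invariant. So (7) gives $e(2\gamma-2)\equiv20\pmod{50}$.

If $e=4$ or $e=5$, the hyperplane section is a nondegenerate space curve of degree at most $5$. Then $\gamma\le2$, so $|e(2\gamma-2)|\le10$. This contradicts the congruence.

If $e=2$, the covering involution is a birational self-map of $A$, and hence an automorphism. Since $\operatorname{End}(A)=\mathbb Z$, it has the form $p\mapsto\pm p+c$. The group $T$ normalizes the covering group of order two, and so commutes with it. This forces the sign $+$, and then $c$ has order two. The translation preserves the indeterminacy locus $T$ of $A\dashrightarrow\mathbb P^4$, so $c\in T$. This is impossible, because $T$ has odd order.

Hence $e=1$ and $\deg Y=20$.

**Step 4: a general hyperplane section of $Y$ lies on no quadric in its hyperplane.** First, $Y$ itself lies on no quadric. The quadratic forms vanishing on $Y$ form a representation of $\mathcal H$ with nontrivial central character, so the dimension of this space is divisible by $5$. If it were nonzero, $Y$ would lie on two distinct irreducible quadrics and have degree at most $4$.

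Now we repeat Roth's classical lifting argument. Suppose that the sections of $Y$ by two general hyperplanes $\ell_1=0$ and $\ell_2=0$ lie on quadric surfaces. Each quadric cuts the plane $\ell_1=\ell_2=0$ in a conic through the same $20$ points, no three of which are collinear. The two conics coincide. After scaling, the two equations therefore extend to a single quadratic form $Q$ on $\mathbb P^4$.

Adding a multiple of $\ell_1\ell_2$, we can make $Q$ vanish at a point of $Y$ outside both hyperplanes. Since $Q$ does not vanish on $Y$, it cuts $Y$ in a scheme of pure dimension one and degree $40$. The two hyperplane sections already account for this degree, leaving no component through the extra point. This is a contradiction.

**Step 5: $Y$ has only finitely many singular points.** Suppose otherwise. The reduced union $\Gamma$ of the curves in $\psi^{-1}(\operatorname{Sing}Y)$ is nonzero and $T$-invariant. By (7), $H\Gamma\ge50$.

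Let $Z$ be a general hyperplane section of $Y$. It is integral of degree $20$, and its normalization $\psi^{-1}(Z)$ has genus $36$. The normalization meets $\Gamma$ in at least $50$ distinct points, and all of them lie over singular points of $Z$.

A singular point with $r$ branches has $\delta$-invariant at least $\max(1,r-1)\ge r/2$. Consequently
$$p_a(Z)\ge36+25=61 .$$
By Step 4 and Halphen's bound, $p_a(Z)\le57$. This is a contradiction.

**Step 6: conclusion.** The finite birational morphism $\psi$ is an isomorphism over the smooth locus of $Y$. By Step 5, (6) and Lemma 5, it is a closed embedding. Its image has degree $20$ and sectional genus $36$, and each exceptional curve has degree $2$. This proves Theorem B. ∎

Together with [DS], this places the maximal degree of a smooth surface in $\mathbb P^4$ not of general type between $20$ and $52$. We do not determine its exact value.
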